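\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\avg}[1]{\langle #1\rangle}

\begin{document}

\title{Set Covering Below $\ln k$ by Solving the LP Twice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weighted $k$-Set Cover asks for a cheapest cover of a universe by given sets, each of size at most $k$. The greedy algorithm has approximation ratio $H_k=\ln k+O(1)$, and a ratio of $\ln k-O(\ln\ln k)$ is NP-hard to achieve. The best previous algorithms save $\Theta(\log^2k/k)$ over $H_k$ with weights (\emph{Gupta, Lee and Li, SOSA '23}), and about $0.64$ without weights (\emph{F\"urer and Yu, ISAAC '11}).

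Can the saving grow with $k$? We show that it can, for arbitrary weights: there is a polynomial-time algorithm with ratio $\ln k-(1-o(1))\ln\ln\ln k$. The same bound holds for the integrality gap of the standard LP.

The algorithm stops randomized rounding slightly early and solves the LP again on the uncovered elements. We prove that the LP value has by then collapsed to a vanishing fraction of its initial value. The algorithm can be derandomized for each fixed $k$, and a simple example shows that we have located the collapse up to lower-order terms.
\end{abstract}

\section{Introduction}

An instance of weighted Set Cover consists of a universe $U$ and a family $\cS$ of subsets of $U$ with weights $w(S)>0$. The goal is to cover $U$ by sets of minimum total weight. In $k$-Set Cover, no set has more than $k$ elements. The greedy algorithm finds a cover whose cost is at most $H_k=1+\frac12+\dots+\frac1k$ times the value of the standard LP relaxation~\cite{Joh74,Lov75,Chv79}. In the other direction, Trevisan~\cite{Tre01}, building on Feige~\cite{Fei98}, showed that a ratio of $\ln k-O(\ln\ln k)$ is NP-hard.

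Many algorithms improve on greedy, but each saves only a bounded amount. For unit weights, a line of work based on matchings and set packing (e.g.,~\cite{GHY93,DF97,Lev09,ACK09}) led to the ratio $H_k-0.6402+\Theta(1/k)$ of F\"urer and Yu~\cite{FY11}, who suggested that it might be best possible. For general weights, Hassin and Levin~\cite{HL05} obtained $H_k-\Omega(1/k^8)$. Gupta, Lee and Li~\cite{GLL23}, whose paper is the starting point for this one, used non-oblivious local search to get $H_k-\Omega(\log^2k/k)$ in time $n^{O(k)}$, where $n$ is the input size. To our knowledge this is the best ratio known, so with weights even a constant saving was open.

The integrality gap is in a similar state. For unit weights it is at most $H_k-1/6$, by a result of Fujito and Okumura (see~\cite{BH26}), and at least $\ln k-12\ln\ln k$ for large $k$~\cite{MK04}. Berger and Holzman~\cite{BH26} recently showed that the unit-weight gap is $3/2$ when $k=3$.

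Is $\ln k-O(1)$ the right answer? Our main result shows that it is not, either for algorithms or for the LP.

\begin{theorem}\label{thm:main}
For all sufficiently large $k$, there is a randomized polynomial-time algorithm for weighted $k$-Set Cover whose expected cost is at most
\[
\ln k-\ln\ln\ln k+O(\ln\ln\ln\ln k)
\]
times the LP optimum. The polynomial does not depend on $k$. A deterministic algorithm achieves the same guarantee in time $f(k)\poly(n)$, for a computable function $f$.
\end{theorem}

The algorithm is short. Sampling sets at $\ln(k/\lambda)$ times their LP values leaves about $\lambda$ uncovered elements in an average set. Finishing with the same LP solution costs about $\ln\lambda$ more times its value, so we solve the LP again instead. We prove that for $\lambda=(\ln\ln k)^{1-o(1)}$ the new LP value is negligible. Informally, the old solution uses typical sets, while the new one can concentrate on the rare sets in which unusually many elements survived.

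The difficulty is that survival events can be strongly correlated, and we assume nothing about how sets overlap. We therefore argue in the dual, using \emph{test moves} as one does in the analysis of local search. Our moves act on the random sample: to \emph{plant} an element is to delete all sampled sets that contain it. We choose a dual solution that changes little under planting. If a set typically carried a noticeable dual load, then planting more of its elements would overload it.

Several ingredients come from elsewhere. Re-solving an LP after sampling from it appears in iterative randomized rounding~\cite{BGRS13}. Stability through a strongly convex regularizer is an idea from learning theory~\cite{BE02}, and planting is the size-bias coupling of the Stein--Chen method~\cite{BHJ92}. It is known from the R\"odl nibble~\cite{FR85} that very small overlaps between sets allow efficient covers, although we do not use those results.

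Theorem~\ref{thm:main} is asymptotic. It needs $k$ to be extremely large and gives nothing new for small $k$. A gap to the hardness bound also remains.

Section~\ref{sec:alg} gives the algorithm and reduces its analysis to the collapse of the LP value. Sections~\ref{sec:dual}, \ref{sec:moves} and~\ref{sec:combine} prove the collapse, and Section~\ref{sec:det} removes the randomness. Section~\ref{sec:lb} shows that the term $\ln\ln\ln k$, including its coefficient, is tight for this approach.

\section{Set Cover with Two Rounds of Sampling}\label{sec:alg}

We allow $\cS$ to contain repeated sets. For $R\subseteq U$, write
\[
\LP(R):=\min\Big\{\sum_S w(S)z_S \;\Big|\; z\ge0,\ \sum_{S\ni v}z_S\ge1\ \ \forall v\in R\Big\}.
\]
Let $m_v:=\min_{S\ni v}w(S)$. For a vector $y$ indexed by $U$, let $y(S):=\sum_{v\in S}y_v$, and write $a_+:=\max\{a,0\}$.

Fix a fractional cover $x$ of $U$, with cost $W:=\sum_Sx_Sw(S)$. The only fact about set sizes that the randomized algorithm needs is
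\begin{equation}\label{eq:size}
\sum_Sx_Sw(S)\,|S|\le kW .
\end{equation}
Since $x$ covers every element, (\ref{eq:size}) implies $m(U)\le kW$. Throughout, $k$ is sufficiently large and all implicit constants are absolute.

\subsection{The Algorithm}

Given $\lambda\in[1,k]$, let $t:=\ln(k/\lambda)$ and do the following.
\begin{quote}
\textbf{Step 1.} Take each set $S$ independently with probability $1-e^{-tx_S}$. Let $R$ be the set of uncovered elements.

\textbf{Step 2.} Compute an optimal solution $z$ for $\LP(R)$. Take each set $S$ independently with probability $1-\lambda^{-z_S}$.

\textbf{Step 3.} For each element that is still uncovered, take a cheapest set containing it.
\end{quote}
An element reaches Step 3 with probability at most $e^{-t}/\lambda=1/k$. So the expected cost is at most
\begin{equation}\label{eq:cost}
(\ln k-\ln\lambda)\,W+\ln\lambda\cdot\E[\LP(R)]+W .
\end{equation}
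Let $L:=\ln\ln k$, let $\mu$ be the largest integer with $10\mu^82^\mu\le L$, and set
\begin{equation}\label{eq:params}
M:=2^\mu,\qquad \lambda:=M/\mu=\Theta(L/\ln^9L).
\end{equation}

\begin{theorem}[Collapse]\label{thm:collapse}
If $x$ satisfies~(\ref{eq:size}) and $\lambda$ is given by~(\ref{eq:params}), then $\E[\LP(R)]=O(W/\mu)$.
\end{theorem}

Since $\ln\lambda\le\mu$, the middle term of~(\ref{eq:cost}) is then $O(W)$, and the expected cost is at most
\begin{equation}\label{eq:final}
\big(\ln k-\ln L+9\ln\ln L+O(1)\big)\,W .
\end{equation}
Taking $x$ to be an optimal LP solution gives the randomized part of Theorem~\ref{thm:main}. (To avoid irrational numbers, one can sample with the larger probabilities $\min\{1,\lceil t\rceil x_S\}$ and $\min\{1,\lceil\ln\lambda\rceil z_S\}$. This adds at most $2W$ to the bound.)

\subsection{The Integrality Gap and Dominating Sets}

The bound~(\ref{eq:final}) is relative to $x$, so it bounds the integrality gap. Because~(\ref{eq:size}) constrains only the average set size, we also improve the classical bound of $\frac{1+\ln(\delta+1)}{\delta+1}\,n$ on the domination number (see~\cite{AS16}).

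\begin{corollary}
For large $\delta$, every graph with $n$ vertices and minimum degree $\delta$ has a dominating set of size at most $\big(\ln\delta-\ln\ln\ln\delta+O(\ln\ln\ln\ln\delta)\big)\frac{n}{\delta+1}$.
\end{corollary}

\begin{proof}
Start with the $n$ closed neighborhoods, each of weight $1$. Keep each vertex in exactly $\delta+1$ of them and delete it from the rest. Then $x\equiv1/(\delta+1)$ is a fractional cover satisfying~(\ref{eq:size}) with $k=\delta+1$, and~(\ref{eq:final}) applies.
\end{proof}

\section{A Stable Dual Solution}\label{sec:dual}

In proving Theorem~\ref{thm:collapse} we may assume that $x$ is \emph{exact}, meaning that $\sum_{S\ni v}x_S=1$ for all $v$. To see this, let $\xi$ be uniform in $(0,1]$ and put $S^\xi:=\{v\in S:\xi\sum_{T\ni v}x_T\le1\}$. Add each of the finitely many possible sets $S^\xi$ to the system as a \emph{piece} of $S$, with weight $w(S)$. Move the value $x_S$ to the pieces of $S$ in proportion to their probabilities. The new solution is exact and satisfies~(\ref{eq:size}), while $W$ and the function $\LP(\cdot)$ are unchanged. Taking $S$ whenever one of its pieces is sampled reproduces the original Step~1, so this change can only enlarge $R$.

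\subsection{Scales and Planting}

View Step 1 in continuous time: each set $S$ \emph{arrives} according to an independent Poisson process of rate $x_S$. Let $\cF_\tau$ be the history up to time $\tau$, and let $U_\tau$ be the set of elements uncovered at that time. Then $R=U_t$, and each element lies in $U_\tau$ with probability $e^{-\tau}$. By~(\ref{eq:size}),
\begin{equation}\label{eq:mass}
\sum_Sx_Sw(S)\,\E|S\cap U_{t-\ell}|\le\lambda e^{\ell}\,W\qquad(0\le\ell\le t).
\end{equation}

Let $Q:=M^{10}$ and $I:=\mu^7M$. For each \emph{scale} $i\in\{0,\dots,I\}$, define
\[
\ell_i:=t\,Q^{-i},\qquad t_i:=t-\ell_i,\qquad \eps_i:=\frac1{Q\ell_i}.
\]
We have $\ln(Q^{I+1})\le7\mu^8M\le0.7L\le\ln t$, so $\ell_i\ge Q$ at every scale. The \emph{codegree} of two elements is $x(u,v):=\sum_{S\supseteq\{u,v\}}x_S$, and the \emph{neighbors} of $v$ at scale $i$ are
\[
N_i(v):=\{u\in U: x(u,v)\ge\eps_i\}.
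\]
The neighbor relation is symmetric, and $N_0(v)\supseteq N_1(v)\supseteq\dots\supseteq N_I(v)\ni v$.

When working at scale $i$, we write $\ell:=\ell_i$ and $V:=U_{t_i}$, and we let $\omega$ be the collection of sets that arrive during $(t_i,t]$. It is independent of $\cF_{t_i}$, and $R$ equals $R(\omega):=V\setminus\bigcup_{T\in\omega}T$. \emph{Planting} a set $J\subseteq V$ replaces $\omega$ by
\[
\omega^J:=\{T\in\omega:T\cap J=\emptyset\}.
\]
We abbreviate $\omega^{\{u\}}$ to $\omega^u$. Given $\cF_{t_i}$, the collection $\omega^J$ has the law of $\omega$ conditioned on $J\subseteq R(\omega)$. This event has probability at least $e^{-\ell|J|}$, with equality when $|J|=1$. Hence, conditionally on $\cF_{t_i}$,
\begin{align}
\E f(\omega^v)&=e^{\ell}\,\E f(\omega)&&\text{if $v\in V$ and $f(\omega)=0$ whenever $v\notin R(\omega)$},\label{eq:plant1}\\
\E f(\omega^J)&\le e^{\ell|J|}\,\E f(\omega)&&\text{if $J\subseteq V$ and $f\ge0$}.\label{eq:plantJ}
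\end{align}

\subsection{Regularizing the Dual}

For $R\subseteq U$, let $Y(R)$ be the set of vectors $y\ge0$ supported on $R$ with $y(S)\le w(S)$ for all $S\in\cS$. By duality, $\LP(R)=\max_{y\in Y(R)}y(U)$. Define
\[
\|y\|^2:=\sum_v\frac{y_v^2}{m_v},\qquad \Psi(y):=y(U)-\tfrac12\|y\|^2,
\]
and let $y^R$ be the unique maximizer of $\Psi$ over $Y(R)$. Every $y\in Y(R)$ has $y_v\le m_v$, and so $\Psi(y)\ge y(U)/2$. As $x$ is exact, this gives
\begin{equation}\label{eq:dual}
\LP(R)\le2\Psi(y^R)\le2y^R(U)=2\sum_Sx_S\,y^R(S).
\end{equation}

\begin{lemma}[Stability]\label{lem:stable}
If $R\subseteq R'$ and $\cC\subseteq\cS$ covers $R'\setminus R$, then $\|y^{R'}-y^R\|^2\le2w(\cC)$.
\end{lemma}

\begin{proof}
Write $y:=y^R$ and $y':=y^{R'}$. Since $y\in Y(R')$, optimality of $y'$ gives $\nabla\Psi(y')\cdot(y-y')\le0$. Expanding the quadratic $\Psi$ around $y'$, we get $\Psi(y)\le\Psi(y')-\frac12\|y-y'\|^2$. On the other hand, setting $y'$ to zero outside $R$ gives a point of $Y(R)$ and lowers $\Psi$ by at most $y'(R'\setminus R)\le w(\cC)$. So $\Psi(y)\ge\Psi(y')-w(\cC)$.
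\end{proof}

\subsection{Heavy Elements}

For a set $S$ and a threshold $\theta\in[1/M,1]$, the \emph{heavy} elements are those in
\[
A:=\{v\in S: y^R_v\ge\theta\,w(S)\}.
\]
Thus $A\subseteq S\cap R$. The constraint $y^R(S)\le w(S)$ gives
\begin{equation}\label{eq:heavy}
|A|\le1/\theta\le M\qquad\text{and}\qquad\int_{1/M}^1|A|\,d\theta\le1 .
\end{equation}
Most random variables below depend on $S$ and $\theta$, and we suppress this in the notation. The \emph{average} of such a variable $G$ is
\[
\avg{G}:=\frac1W\sum_Sx_Sw(S)\int_{1/M}^1\E[G]\,d\theta .
\]
We have $y^R(S)/w(S)\le|S\cap R|/M+\int_{1/M}^1|A|\,d\theta$. Together with~(\ref{eq:dual}) and~(\ref{eq:mass}), this yields
\begin{equation}\label{eq:goal}
\E[\LP(R)]\le2W\big(1/\mu+\avg{|A|}\big).
\end{equation}
It therefore suffices to show that $\avg{|A|}=O(1/\mu)$.

At a given scale, write $y(\omega)$ and $A(\omega)$ for the dual solution and the heavy set determined by $R(\omega)$. We first show that planting $u$ rarely makes a heavy element light, unless its codegree with $u$ is large. For $0\le g\le i$, count these failures at scale $i$ by
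\[
F_{i,g}:=e^{-\ell}\sum_{u\in S\cap V}\big|A(\omega)\setminus\big(A(\omega^u)\cup N_{i-g}(u)\big)\big| .
\]

\begin{lemma}[Non-neighbors Stay Heavy]\label{lem:far}
For $0\le g\le i\le I$, we have $\avg{F_{i,g}}\le M^{-5g-3}$.
\end{lemma}

\begin{proof}
Let $\eps:=\eps_{i-g}$ and $\eta:=\sqrt{\eps\ell}=M^{-5g-5}$. For $u\in V$, let $\Delta^u:=y(\omega^u)-y(\omega)$. The sets of $\omega$ that contain $u$ cover $R(\omega^u)\setminus R(\omega)$, so Lemma~\ref{lem:stable} gives
\[
\E\big[\|\Delta^u\|^2\mid\cF_{t_i}\big]\le2\ell\sum_{T\ni u}x_Tw(T).
\]
By~(\ref{eq:mass}), it follows that $\E\sum_{u\in V}\|\Delta^u\|^2\le2\ell\lambda e^\ell W$.

Fix $S$, $\omega$ and $u\in S\cap V$. At most $M$ elements $v$ lie in $A(\omega)$ for some $\theta\in[1/M,1]$. For each of them, the thresholds $\theta$ with $v\in A(\omega)\setminus A(\omega^u)$ have measure at most $|\Delta^u_v|/w(S)$. Moreover, since $m_v\le w(S)$,
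\[
|\Delta_v^u|\le\eta\,w(S)+\frac{(\Delta^u_v)^2}{\eta\,m_v}.
\]
Now sum over $S$ with coefficients $x_S$. A pair $(u,v)$ with $v\notin N_{i-g}(u)$ receives total coefficient at most $x(u,v)<\eps$, so
\[
W\avg{F_{i,g}}\le e^{-\ell}\,\E\Big[\eta M\sum_Sx_Sw(S)|S\cap V|+\frac\eps\eta\sum_{u\in V}\|\Delta^u\|^2\Big]\le\lambda(M+2)\,\eta\,W .
\]
The claim follows because $\lambda(M+2)\le M^2$.
\end{proof}

\section{Test Moves at a Single Scale}\label{sec:moves}

Let $\kappa:=\mu^3$, and consider this test move at scale $i$:
\begin{quote}
Select each $v\in S\cap V$ independently with probability $\kappa e^{-\ell}$. Among the selected elements, find those with $v\in A(\omega^v)$, and plant them all together.
\end{quote}
By~(\ref{eq:plant1}), the move plants $\kappa\,\E|A|$ elements in expectation. If they all stayed heavy, we would get $\kappa\,\E|A|\le1/\theta$, which is more than we need.

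This argument has a gap. Planting $g$ elements can make a failure about $(\kappa M)^g$ times likelier, so Lemma~\ref{lem:far} protects only pairs that are non-neighbors at scale $i-g$. To handle the other pairs, we count heavy \emph{pairs} of neighbors. If each planted element brings about $c$ heavy neighbors with it, then $g\approx M/c$ elements already overload $S$. The damage from pairs that are neighbors at scale $i-g$ but not at scale $i$ can then be charged to the drop in the pair count between these scales.

We also discard sets that retain too many elements. Let
\[
Z_\tau:=e^{\tau-t}\,|S\cap U_\tau|=\E\big[|S\cap R|\bigm|\cF_\tau\big],
\]
and let $\sigma$ be the first time $\tau\in[0,t]$ with $Z_\tau\ge M$, or $\infty$ if there is none. Define
\begin{align*}
P_i&:=\one[\sigma>t_i]\sum_{v\in A}|A\cap N_i(v)|,\\
X_i(v)&:=\one[\sigma>t_i]\;e^{-\ell_i}\,|S\cap U_{t_i}\cap N_i(v)|,\\
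D_i&:=\sum_{v\in A}|A\cap N_i(v)|\cdot X_i(v).
\end{align*}
So $P_i$ counts ordered pairs of heavy neighbors. The variable $X_i(v)$ is determined by $\cF_{t_i}$, and when $\sigma>t_i$ the move selects $\kappa X_i(v)$ neighbors of $v$ in expectation. Our \emph{potential} is $\Phi_i:=\avg{P_i}$. Both $P_i$ and $\Phi_i$ are non-increasing in $i$.

\begin{lemma}[Single Scale]\label{lem:scale}
For $4M\le i\le I$,
\[
\Phi_i\le O(1/\mu)+48\mu^4\avg{D_i}+16\mu^3\sum_{c\in\{1,2,4,\dots,M\}}c\,\big(\Phi_{i-4M/c}-\Phi_i\big).
\]
\end{lemma}

\begin{proof}
Fix $S$ and $\theta$, and condition on a history $\cF_{t_i}$ with $\sigma>t_i$. All expectations are conditional until the last step.

For $v\in A(\omega)$, let $d(v,\omega):=|A(\omega)\cap N_i(v)|$, which lies in $[1,M]$. The \emph{class} of $v$ in $\omega$ is the power of two $c$ with $c\le d(v,\omega)<2c$; elements outside $A(\omega)$ have no class. The \emph{cluster} of $v$ is
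\[
C(v,\omega):=\{z\in A(\omega)\cap N_i(v): d(z,\omega)\le d(v,\omega)\},
\]
and it contains $v$. Of any two heavy neighbors, one lies in the cluster of the other, so $\sum_v|C(v,\omega)|\ge P_i/2$. Also $\sum_vd(v,\omega)=P_i$. Therefore
\begin{equation}\label{eq:quarter}
\sum_c\ \sum_{v\text{ of class $c$ in }\omega}\Big(|C(v,\omega)|-\frac c4\Big)\ge\frac{P_i}4 .
\end{equation}

\paragraph{The test move.}
Fix a class $c$, and put $g:=4M/c$ and $\rho:=\kappa e^{-\ell}\le1$. Let $\Pi$ contain each element of $S\cap V$ with probability $\rho$, independently of each other and of $\omega$. Let $\Pi_c$ consist of those $v\in\Pi$ that have class $c$ in $\omega^v$. For $v\in\Pi_c$, define
\[
C_v:=C(v,\omega^v),\qquad C'_v:=C_v\setminus\bigcup_{u\in\Pi_c\setminus\{v\}}N_{i-g}(u).
\]
We have $|C_v|<2c$. The sets $C_v'$ are pairwise disjoint, because $C_u\subseteq N_i(u)\subseteq N_{i-g}(u)$. The \emph{loss} is
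\[
\Lambda:=\sum_{v\in\Pi_c}\Big(|C_v\setminus C'_v|+2c\cdot\one[v\notin C'_v]\Big).
\]

Say that $u$ \emph{disturbs} a collection $\omega'$ if $A(\omega')\setminus N_{i-g}(u)\not\subseteq A((\omega')^u)$. Call $u\in\Pi$ \emph{bad} if there is a set $J\subseteq\Pi\setminus\{u\}$ such that $|J|<g$, $J\subseteq A(\omega^J)$, and $u$ disturbs $\omega^J$. Let $\Gamma$ be the number of bad elements. We will plant elements of
\[
\Pi':=\{v\in\Pi_c:\ v\in C'_v,\ |C'_v|>c/4,\ v\text{ is not bad}\}.
\]

We claim that $C'_v\subseteq A(\omega^J)$ whenever $v\in J\subseteq\Pi'$ and $|J|\le g$. This holds by definition when $|J|=1$. Otherwise pick $u\in J\setminus\{v\}$ and let $J':=J\setminus\{u\}$. By induction, $A(\omega^{J'})$ contains $C'_{v'}$ for all $v'\in J'$, so it contains both $J'$ and $C_v'$. Since $u$ is not bad, it does not disturb $\omega^{J'}$. As $C'_v$ avoids $N_{i-g}(u)$, we get $C'_v\subseteq A(\omega^J)$, which proves the claim.

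If $|\Pi'|\ge g$, planting $g$ of its elements would produce more than $gc/4=M$ heavy elements, contradicting~(\ref{eq:heavy}). So the claim applies to $J=\Pi'$, and $\sum_{v\in\Pi'}|C'_v|\le1/\theta$. Accounting for the three ways in which an element of $\Pi_c$ can fail to be in $\Pi'$, we obtain
\begin{equation}\label{eq:pack}
\sum_{v\in\Pi_c}\Big(|C_v|-\frac c4\Big)\le\frac1\theta+\Lambda+2c\,\Gamma .
\end{equation}
By~(\ref{eq:plant1}), the expectation of the left side is $\kappa$ times the expectation of the inner sum in~(\ref{eq:quarter}). It remains to bound $\E\Gamma$ and $\E\Lambda$.

\paragraph{Bad elements.}
Take a union bound over $u\in S\cap V$ and $J\subseteq(S\cap V)\setminus\{u\}$ with $|J|<g$, and apply~(\ref{eq:plantJ}):
\begin{align}
\E\Gamma&\le\sum_{u,J}\rho^{|J|+1}\Pr\big[J\subseteq A(\omega^J),\ u\text{ disturbs }\omega^J\big]\notag\\
&\le\rho\sum_u\E\Big[\one[u\text{ disturbs }\omega]\sum_{J\subseteq A(\omega),\,|J|<g}\kappa^{|J|}\Big]
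\le\kappa M^{2g}\,\E F_{i,g}.\label{eq:bad}
\end{align}
The last step uses $\sum_{j<g}(\kappa M)^j\le(\kappa M)^g$ and $\kappa\le M$.

\paragraph{The loss.}
Let $\phi(v,z,\omega):=\one[z\in C(v,\omega)]+2c\cdot\one[z=v]$ if $v$ has class $c$ in $\omega$, and $\phi(v,z,\omega):=0$ otherwise. It vanishes unless $v,z\in A(\omega)$. If $v$ has class $c$ and $z\in C(v,\omega)$, then $v$ is a heavy neighbor of $z$ and $d(z,\omega)<2c$. So for heavy $v$ and heavy $z$ respectively,
\begin{equation}\label{eq:phi}
\sum_z\phi(v,z,\omega)\le3d(v,\omega)\le3M,\qquad
\sum_v\phi(v,z,\omega)\le\min\{3d(z,\omega),\,4c\}.
\end{equation}
Each $z\in C_v\setminus C'_v$ lies in $N_{i-g}(u)$ for some $u\in\Pi\setminus\{v\}$ with $u\in A(\omega^u)$. Hence
\[
\E\Lambda\le\rho^2\sum_{u,v\in S\cap V}\ \sum_{z\in N_{i-g}(u)}\E\Big[\phi(v,z,\omega^v)\,\one[u\in A(\omega^u)]\Big].
\]
For every outcome $\omega$, each nonzero term falls under at least one of the following cases.
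\begin{itemize}
\item \emph{$u\in N_i(v)\cup N_i(z)$.} Given $v$ and $z$, there are at most $e^\ell(X_i(v)+X_i(z))$ such $u$. Drop the indicator, and apply~(\ref{eq:plant1}) to $v$. By~(\ref{eq:phi}), these terms contribute at most
\[
\kappa^2\,\E\sum_{v,z}\phi(v,z,\omega)\big(X_i(v)+X_i(z)\big)\le6\kappa^2\,\E D_i .
\]

\item \emph{$u\notin N_i(v)$ and $u\in A(\omega^u)\setminus A(\omega^{\{u,v\}})$.} Bound the sum of $\phi$ over $z$ by $3M$, and then apply~(\ref{eq:plant1}) to $u$. These terms contribute at most
\[
3M\rho^2e^\ell\sum_{v\in S\cap V}\ \sum_{u\notin N_i(v)}\Pr\big[u\in A(\omega)\setminus A(\omega^v)\big]=3M\kappa^2\,\E F_{i,0}.
\]

\item \emph{$u\notin N_i(z)$ and $u\in A(\omega^{\{u,v\}})$.} Such a term is at most $\phi(v,z,\omega^v)\,\one[u\in A((\omega^v)^u)]$, which is a function of $\omega^v$. Apply~(\ref{eq:plant1}) to $v$, and then bound the sum of $\phi$ over $v$ by $4c$. These terms contribute at most
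\[
4c\rho^2e^\ell\sum_{u\in S\cap V}\ \sum_{z\in N_{i-g}(u)\setminus N_i(u)}\Pr\big[z\in A(\omega),\ u\in A(\omega^u)\big].
\]
The probability here is at most $\Pr[z\in A(\omega)\setminus A(\omega^u)]+\Pr[u,z\in A(\omega^u)]$. By~(\ref{eq:plant1}), the second summand equals $e^\ell\Pr[u,z\in A(\omega)]$. So the contribution is at most $4c\kappa^2\,\E[F_{i,0}+P_{i-g}-P_i]$.
\end{itemize}
Since $c\le M$, the three cases add up to
\begin{equation}\label{eq:loss}
\E\Lambda\le\kappa^2\,\E\big[6D_i+4c(P_{i-g}-P_i)+7MF_{i,0}\big].
\end{equation}

\paragraph{Summing up.}
Substitute~(\ref{eq:bad}) and~(\ref{eq:loss}) into the expectation of~(\ref{eq:pack}), divide by $\kappa$, and sum over the classes. With~(\ref{eq:quarter}), and with $g=4M/c$ in each term, this gives
\[
\frac{\E P_i}4\le\sum_c\E\Big[\frac1{\kappa\theta}+6\kappa D_i+4\kappa c\,(P_{i-g}-P_i)+7\kappa MF_{i,0}+2M^{2g+1}F_{i,g}\Big].
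\]
For histories with $\sigma\le t_i$ the inequality also holds, as its left side is zero and every term on its right is nonnegative. So we may remove the conditioning and average over $S$ and $\theta$. The first term in the brackets averages to $(\ln M)/\kappa\le1/\mu^2$. By Lemma~\ref{lem:far}, the last two together average to at most $8/M$. There are $\mu+1\le2\mu$ classes, and the lemma follows.
\end{proof}

\section{Combining the Scales}\label{sec:combine}

The differences of potentials in Lemma~\ref{lem:scale} telescope when summed over $i$. For the terms $D_i$ we need to know that a surviving element cannot have many surviving neighbors at many scales. The reason is that the survival of $v$ protects its neighbors, which pushes $Z_\tau$ upwards, and $Z_\tau$ is stopped at $M$. We prove the precise statement in Appendix~\ref{sec:near}.

\begin{lemma}[Few Neighbors]\label{lem:near}
For $v\in S$, let $X(v):=\sum_{i=1}^IX_i(v)$. For every integer $q\ge0$,
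\[
\Pr\big[X(v)>5Mq\bigm|v\in R\big]\le2^{-q}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
By Lemma~\ref{lem:near},
\[
\E\big[(X(v)-15\mu M)_+\bigm|v\in R\big]\le5M\sum_{q\ge3\mu}2^{-q}=10/M^2 .
\]
For $i>j$ we have $N_i(v)\subseteq N_j(v)$, and $X_i(v)=0$ unless $\sigma>t_j$. Hence
\[
\sum_{i=j+1}^ID_i\le15\mu M\,P_j+M\sum_{v\in S\cap R}(X(v)-15\mu M)_+ .
\]
Averaging and using~(\ref{eq:mass}), we get
\begin{equation}\label{eq:sumD}
\sum_{i=j+1}^I\avg{D_i}\le15\mu M\,\Phi_j+10\lambda/M\le15\mu M\,\Phi_j+1 .
\end{equation}

Let $B:=2000\mu^5M$. Take any $j\ge0$ such that $j':=j+4M+B\le I$, and sum Lemma~\ref{lem:scale} over the $B$ scales $j+4M<i\le j'$. Since $\Phi$ is non-increasing, the left sides add up to at least $B\Phi_{j'}$. For the same reason, $\sum_i(\Phi_{i-g}-\Phi_i)\le g\Phi_j$ for each $g\le4M$. With~(\ref{eq:sumD}), this gives
\[
B\Phi_{j'}\le O(B/\mu)+48\mu^4(15\mu M\Phi_j+1)+16\mu^3(\mu+1)\cdot4M\Phi_j\le O(B/\mu)+1000\mu^5M\,\Phi_j .
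\]
In other words,
\[
\Phi_{j'}\le\tfrac12\Phi_j+O(1/\mu).
\]
By~(\ref{eq:heavy}), $\Phi_0\le M\avg{|A|}\le M$. For large $\mu$ we have $2\mu(4M+B)\le I$, so we can apply the recurrence $2\mu$ times. This yields $\Phi_I\le M2^{-2\mu}+O(1/\mu)=O(1/\mu)$.

Finally, every element is its own neighbor, so $|A|\le P_I+|A|\cdot\one[\sigma\le t]$. Doob's maximal inequality for the martingale $Z$ gives $\Pr[\sigma\le t]\le\E|S\cap R|/M$. As $\sigma$ does not depend on $\theta$, (\ref{eq:heavy}) and~(\ref{eq:mass}) now imply
\[
\avg{|A|}\le\Phi_I+\lambda/M=O(1/\mu).
\]
The theorem follows from~(\ref{eq:goal}).
\end{proof}

\section{A Deterministic Implementation}\label{sec:det}

We now prove the deterministic part of Theorem~\ref{thm:main}, so all sets have size at most $k$. The obstacle to the method of conditional expectations is that $\LP(R)$ depends on the whole sample. We first bound the number of sets containing each element, and then replace $\LP(R)$ by a sum of local terms, in the spirit of distributed algorithms for covering LPs~\cite{KMW06}.

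\paragraph{Bounding the frequencies.}
We use the argument of Beck and Fiala~\cite{BF81}. Let $x$ be an optimal LP solution and start with $\xi:=(k^2+k)x$. Call an element \emph{active} if it lies in more than $k$ sets whose coordinates in $\xi$ are not integers. As long as non-integer coordinates exist, they outnumber the active elements. So there is a nonzero direction, supported on these coordinates, that preserves the coverage of all active elements and does not increase the cost. Move in this direction until another coordinate becomes an integer, and repeat.

After an element becomes inactive, its coverage changes by at most $k$. The final integer vector $\xi\ge0$ therefore covers every element at least $k^2$ times. Form a new instance with $\xi_S$ copies of each set $S$, keeping each element in exactly $k^2$ of the copies that contain it. Giving every copy the value $1/k^2$ is a fractional cover of cost $W\le(1+1/k)\LP(U)$. Any cover of the new instance gives a cover of the original one at no greater cost, so we work with the new instance from now on.

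\paragraph{A local estimate.}
Let $\Psi^*(R)$ be the maximum of
\[
\widetilde\Psi(y):=\Psi(y)-\sum_S\frac{(y(S)-w(S))_+^2}{2w(S)}
\]
over all $y\ge0$ supported on $R$. By~(\ref{eq:dual}), $\Psi^*(R)\ge\LP(R)/2$. An optimal solution $z$ for $\LP(R)$ has $z_S\le1$, so every such $y$ satisfies
\[
y(U)\le\sum_Sz_S\,y(S)\le\sum_S\Big(z_Sw(S)+\frac{z_Sw(S)}2+\frac{(y(S)-w(S))_+^2}{2w(S)}\Big).
\]
Thus $\Psi^*(R)\le\frac32\LP(R)$.

Every vector $h$ satisfies $\sum_Sh(S)^2/w(S)\le k\sum_S\sum_{v\in S}h_v^2/m_v=k^3\|h\|^2$. In the norm $\|\cdot\|$, the function $\widetilde\Psi$ is therefore $1$-strongly concave and $\beta$-smooth, where $\beta:=k^3+1$. Starting from $y=0$, run $\beta$ steps of projected gradient ascent:
\[
y_v\leftarrow\Big(y_v+\frac{m_v}{\beta}\,\partial_v\widetilde\Psi(y)\Big)_+\qquad\text{simultaneously for all $v\in R$}.
\]
Each step multiplies the gap to $\Psi^*(R)$ by at most $1-1/\beta$. (The new value is at least $\widetilde\Psi(y')-\frac{\beta-1}2\|y'-y\|^2$ for every feasible $y'$. Take $y'=y+(y^*-y)/\beta$, with $y^*$ the maximizer, and use strong concavity.) So the final value $G(R)$ is at least $\Psi^*(R)/2$, and
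\[
\LP(R)\le4G(R)\le6\,\LP(R).
\]

\paragraph{Fixing the sample.}
A gradient step at $v$ reads only the elements that share a set with $v$. Hence $G(R)$ is a sum of terms, one per element and one per set, each depending on a number of coin flips in Step~1 that is bounded by a function of $k$. If $\cC$ is the sample, the same is true of
\[
w(\cC)+4\lceil\ln\lambda\rceil\,G(R)+m(R)/\lambda .
\]
We can thus compute conditional expectations of this quantity in time $f(k)\poly(n)$, and find a sample for which it is at most its mean. By Theorem~\ref{thm:collapse}, the mean is at most $(t+O(1))W$. Given $R$, Steps 2 and 3 have expected cost at most $\lceil\ln\lambda\rceil\LP(R)+m(R)/\lambda$, and conditional expectations apply to them directly. The total cost is at most $(t+O(1))W$. The factor $1+1/k$ in $W$ is absorbed by the $O(1)$, which completes the proof of Theorem~\ref{thm:main}.

\section{A Matching Lower Bound}\label{sec:lb}

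Could we gain more by stopping Step 1 earlier? Theorem~\ref{thm:collapse} gives a collapse for $\lambda=\Theta(L/\ln^9L)$. The following instance has none once $\lambda\ge L\ln^3L$.

\begin{theorem}[No Earlier Collapse]
For all sufficiently large $k$, there is a unit-weight instance of $k$-Set Cover, with an optimal LP solution $x$ whose cost $W$ equals the integer optimum, such that:
\begin{enumerate}
\item[(a)] for all $\lambda\in[1,k]$, Step 1 has expected cost at least $(\ln(k/\lambda)-\frac12)\,W$;
\item[(b)] for all $\lambda\in[L\ln^3L,\,k]$, we have $\E[\LP(R)]\ge(1-O(1/\ln\lambda))\,W$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $d:=\lceil\ln^2k\rceil$. The universe is the grid $[k]^d$, the sets are its $dk^{d-1}$ axis-parallel lines, and $x\equiv1/d$. Then $W=k^{d-1}=|U|/k$, so $x$ is optimal, and the lines in any one direction form a cover of the same cost. Step 1 has expected cost $dW(1-e^{-t/d})\ge(t-t^2/(2d))W$, which proves~(a).

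For (b), let $\eta:=1/\ln\lambda$ and $\lambda':=\lambda e^{t/d}$, and put
\[
b:=1+(1+\eta)\lambda'=(1+O(\eta))\lambda .
\]
Set $y_v:=1/b$ if $v\in R$ and every line through $v$ contains at most $b$ elements of $R$, and $y_v:=0$ otherwise. Then $y\in Y(R)$.

Condition on $v\in R$ and fix a line through $v$. No other line contains two of its points. So its other $k-1$ points survive independently, each with probability $e^{-t(1-1/d)}=\lambda'/k$. By the Chernoff bound and a union bound over the $d$ lines through $v$,
\[
\Pr[y_v=0\mid v\in R]\le d\,e^{-\eta^2\lambda/3}\le1/\lambda .
\]
The last step holds because $\ln d=O(L)$, while $\eta^2\lambda=\lambda/\ln^2\lambda$ is at least $(1-o(1))L\ln L$ and is much larger than $\ln\lambda$. Since $\E|R|=\lambda W$, we conclude that $\E[\LP(R)]\ge(1-1/\lambda)\lambda W/b=(1-O(\eta))W$.
\end{proof}

On this instance, the bound~(\ref{eq:cost}) is at least $(\ln k-\ln L-3\ln\ln L-O(1))W$ for every choice of $\lambda$. So~(\ref{eq:final}) is the best that~(\ref{eq:cost}) can give, up to the coefficient of $\ln\ln L$. This limits only the present approach. Whether some other algorithm achieves $\ln k-\Omega(\ln\ln k)$ remains open.

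\appendix

\section{The Neighbors of a Surviving Element}\label{sec:near}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
If $Z_0\ge M$, then $\sigma=0$ and $X(v)=0$, so assume $Z_0<M$. All jumps of $Z$ are downwards, and hence $Z_{\tau\wedge\sigma}\le M$ for all $\tau\le t$. In particular, $X_i(v)\le M$ for each $i$.

Write $\Pr_v$ and $\E_v$ for probability and expectation conditioned on $v\in R$. Under this conditioning, the sets containing $v$ do not arrive during $[0,t]$, and all other sets arrive as before. An element $u$ is therefore covered at rate $1-x(u,v)$, and $e^{(1-x(u,v))\tau}\,\one[u\in U_\tau]$ is a martingale on $[0,t]$. It follows that for each $i\ge1$,
\[
Z'_\tau:=e^{\tau-t}\sum_{u\in S\cap U_\tau}e^{-(\tau-t_{i-1})\,x(u,v)},\qquad\tau\in[t_{i-1},t_i],
\]
is a bounded martingale under $\Pr_v$. It starts at $Z_{t_{i-1}}$ and satisfies $Z'_\tau\le Z_\tau$.

For $u\in N_i(v)$ we have $(t_i-t_{i-1})\,x(u,v)\ge1-1/Q\ge\ln2$. So on the event $\sigma>t_{i-1}$,
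\[
Z_{t_i\wedge\sigma}\ge Z'_{t_i\wedge\sigma}+X_i(v)/2 .
\]
Optional stopping for $Z'$ now gives
\[
\E_v\big[X_i(v)\mid\cF_{t_{i-1}}\big]\le2\,\E_v\big[Z_{t_i\wedge\sigma}-Z_{t_{i-1}\wedge\sigma}\mid\cF_{t_{i-1}}\big].
\]
This also holds when $\sigma\le t_{i-1}$, since both sides are then zero. Summing over $i>j$, the right sides telescope, and for every $j\ge0$ we get
\begin{equation}\label{eq:rest}
\E_v\Big[\sum_{i>j}X_i(v)\Bigm|\cF_{t_j}\Big]\le2M .
\end{equation}

The standard iteration behind Khas'minskii's lemma turns this into an exponential tail. Suppose $X(v)>5Mq$, and let $j$ be the first index with $\sum_{i\le j}X_i(v)>5Mq$. Whether a given index is this first one is determined by the history up to that scale. The partial sum at $j$ is at most $5Mq+M$, so $X(v)>5M(q+1)$ requires $\sum_{i>j}X_i(v)>4M$. By~(\ref{eq:rest}) and Markov's inequality, this has conditional probability at most $1/2$. Thus $\Pr_v[X(v)>5M(q+1)]\le\frac12\Pr_v[X(v)>5Mq]$, and the lemma follows by induction on $q$.
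\end{proof}

\end{document}
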